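\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
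\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\D}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\operatorname{loc}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The singular set for a sublinear system]{The singular set of the free boundary for a sublinear system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the whole free boundary of vector-valued almost minimizers of
$$
\int_{B_1}\Big(|\D\uu|^2+\frac{2}{1+q}\la(x)|\uu|^{q+1}\Big)dx,\qquad 0<q<1,
$$
without sign conditions. We show that it is rectifiable and has locally finite $(n-1)$-dimensional measure. Caffarelli's dichotomy holds outside a set of dimension at most $n-3$, and this is optimal: for every $q$ there is a homogeneous minimizer in $\R^3$ whose dead core is a solid circular cone. Blowups are unique outside a set of dimension at most $n-2$, and without exception in the plane.
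\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The system and its free boundary}
Let $n\ge2$, $m\ge1$ and $0<q<1$. We are concerned with maps $\uu:B_1\subset\R^n\to\R^m$ solving
\begin{equation}\label{eq:system}
\Delta\uu=f(\uu):=|\uu|^{q-1}\uu,
\end{equation}
and with the free boundary $\Gamma(\uu):=B_1\cap\p\{|\uu|>0\}$. We have $f=\D F$ for the convex function $F(\vv):=|\vv|^{q+1}/(q+1)$, so every solution minimizes the associated energy.

The case $q=0$ was introduced in \cite{ASUW} as a vectorial obstacle problem. For $0<q<1$, the points of $\Gamma(\uu)$ with a half-space blowup form a $C^{1,\gamma}$ hypersurface \cite{FSW}, which is in fact analytic \cite{FK}. These results do not say how large the rest of the free boundary is, or how $\uu$ behaves there. Nor do they say whether regular points can be recognized from the size of the zero set, as in Caffarelli's theory of the obstacle problem \cite{Caf}. We address these three questions.

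More is known for nonnegative scalar solutions, that is, for the Alt--Phillips problem. There every point of positive density of $\{u=0\}$ is regular and the singular set is rectifiable \cite{AP,Bon}. Carducci and Tortone \cite{CT} recently proved uniqueness of blowups for large classes of nonnegative cones, including all of them when $n\le4$. For scalar solutions that change sign, \cite{FS} analyzes the planar homogeneous solutions and proves that the free boundary consists of two $C^1$ graphs where the solution is close to a one-dimensional one; see \cite{SUW} for $q=0$.

\subsection{Almost minimizers}
Our arguments are variational and apply to a wider class. Fix $0<\al\le1$, $M>2$, and a function $\la\ge1/M$ with $\|\la\|_{C^{0,\al}(B_1)}\le M$.

\begin{definition}[Almost minimizers]
A map $\uu\in W^{1,2}(B_1;\R^m)$ is an almost minimizer if
$$
\int_{B_r(x)}\big(|\D\uu|^2+2\la F(\uu)\big)\le(1+Mr^\al)\int_{B_r(x)}\big(|\D\vv|^2+2\la F(\vv)\big)
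$$
whenever $B_r(x)\Subset B_1$ and $\vv\in\uu+W^{1,2}_0(B_r(x);\R^m)$.
\end{definition}

De Silva, Jeon and Shahgholian \cite{DJS} extended the theory of regular points to almost minimizers, for the potential $(\la_+|\uu^+|^{q+1}+\la_-|\uu^-|^{q+1})/(q+1)$. Our setting is contained in theirs. Indeed, take $\la_\pm=2^{(q-1)/2}\la$. Their energy on $\R^{2m}$-valued maps is convex and invariant under $(\vv,\ww)\mapsto(-\ww,-\vv)$, and on maps $(\uu,-\uu)/\sqrt2$ it equals ours. Averaging competitors with their reflections, we see that $(\uu,-\uu)/\sqrt2$ is an almost minimizer in the sense of \cite{DJS}.

\subsection{Main results}
Set
$$
\ka:=\frac2{1-q}>2,\qquad \be:=(\ka(\ka-1))^{-\ka/2},\qquad H(t):=\be t_+^\ka,\qquad \uu_{x,r}(y):=\frac{\uu(x+ry)}{\la(x)^{\ka/2}r^\ka}.
$$
Let $\Gamma^\ka(\uu)$ be the set of $x\in\Gamma(\uu)$ at which $\uu(y)=O(|y-x|^\ka)$. At such a point the limits of $\uu_{x,r}$ along sequences $r\to0$ are called \emph{blowups}. They are \emph{cones}, meaning nonzero $\ka$-homogeneous solutions of \eqref{eq:system}. The cones depending on one variable are the \emph{half-space solutions} $H(x\cdot\nu)\ee$ and the \emph{two-plane solutions}
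$$
H(x\cdot\nu)\ee_1+H(-x\cdot\nu)\ee_2,
$$
where $\nu,\ee,\ee_1,\ee_2$ are arbitrary unit vectors. The \emph{angle} of a two-plane solution is the angle $\vt\in[0,\pi]$ between $\ee_1$ and $\ee_2$.

\begin{definition}[Types of free boundary points]
We put $\cN:=\{x\in\Gamma(\uu):\D\uu(x)\ne0\}$. The sets $\cR$ of regular points and $\cT$ of two-plane points consist of those $x\in\Gamma^\ka(\uu)$ at which some blowup is a half-space solution or a two-plane solution, respectively. Finally, $\Sigma:=\Gamma(\uu)\setminus(\cN\cup\cR\cup\cT)$.
\end{definition}

\begin{theorem}[Structure of the free boundary]\label{thm:structure}
Let $\uu$ be an almost minimizer and let $K\subset B_1$ be compact. Then
\begin{equation}\label{eq:mink}
\big|\{x:\dist(x,\Gamma(\uu)\cap K)<\de\}\big|\le C\de,\qquad0<\de<1,
\end{equation}
where $C$ depends only on $n,m,q,\al,M,K$ and a bound for $\|\uu\|_{W^{1,2}(B_1)}$. Moreover, $\dim_\cH\Sigma\le n-2$, and each of $\cN$, $\cR$, $\cT$ is contained in a $C^1$ hypersurface near each of its points.

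In particular, $\Gamma(\uu)$ is $(n-1)$-rectifiable with locally finite $\cH^{n-1}$ measure, and $\{\uu=0\}$ has locally finite perimeter.
\end{theorem}

The estimate covers all zeros in $\Gamma(\uu)$, whatever their order. To our knowledge it is new even for sign-changing solutions of the scalar equation.

\begin{theorem}[The dichotomy and its failure in codimension three]\label{thm:dichotomy}
\leavevmode
\begin{enumerate}[\rm(i)]
\item Let $\uu$ be an almost minimizer. The set of points $x\in\Gamma(\uu)\setminus\cR$ with
$$
\liminf_{r\to0}\frac{|\{\uu=0\}\cap B_r(x)|}{|B_r|}>0
$$
has Hausdorff dimension at most $n-3$, and is empty if $n=2$.
\item For every $q\in(0,1)$ there are $a>0$ and a cone $\UU:\R^3=\R^2\times\R\to\R^2$ such that
$$
\{\UU=0\}=\{(z,y):y\le-a|z|\}\cup\{z=0\}.
$$
Thus the bound in {\rm(i)} is attained by a minimizer whenever $n\ge3$ and $m\ge2$.
\end{enumerate}
\end{theorem}

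The cone $\UU$ is a vortex line that ends at the tip of a dead core. In the scalar one-phase problem, singular minimizing cones with a zero set of positive measure occur only for nonconvex energies; see \cite{SY} and the references there. Here the energy is strictly convex.

\begin{theorem}[Uniqueness of blowups]\label{thm:unique}
Let $\uu$ be an almost minimizer and $x_0\in\Gamma^\ka(\uu)$. If $x_0\notin\Sigma$, or if $n=2$, then $\uu$ has a unique blowup $\bb$ at $x_0$.

If $\bb$ is a two-plane solution with angle $\vt$, and $\vt_*:=2\pi/(q+3)$, then for some $\gamma>0$ and all small $r$,
$$
\|\uu_{x_0,r}-\bb\|_{L^2(\p B_1)}\le
\begin{cases}
Cr^\gamma,&\vt<\vt_*,\\
C|\log r|^{-1/(4\ka-3)},&\vt=\vt_*,\\
C|\log r|^{-1/(2\ka-3)},&\vt>\vt_*.
\end{cases}
$$
Near $x_0$, the set $\cT$ lies in a $C^1$ hypersurface whose normal has modulus of continuity $C|\log r|^{-\gamma}$, and $Cr^\gamma$ if $\vt<\vt_*$.
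\end{theorem}

Appendix~\ref{sec:ex} shows that a power rate can fail. We do not prove that the logarithmic exponents are optimal, and uniqueness on $\Sigma$ remains open for $n\ge3$.

Theorems~\ref{thm:structure} and~\ref{thm:unique} rest on a \L ojasiewicz inequality at two-plane solutions (Theorem~\ref{thm:loj}). The energy is not analytic there. Moreover, the two halves can be tilted against each other by a small angle $\theta$, and this deformation does not come from a family of cones. For nonnegative scalar minimizers, where $\vt=0$, it was observed in \cite{CT} that the tilt lowers the energy by an amount of order $\theta^{2\ka-1}$, and this was used to obtain a power rate. For the system, the interaction of the two halves changes sign at $\vt_*$. We compute it by replacing the overlap with an exact one-dimensional solution. The two first integrals of this solution cannot vanish together, and conservation laws turn each of them into a lower bound for the gradient of the energy.

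\subsection{Plan of the paper}
Section~\ref{sec:blowup} collects the results we need from \cite{DJS} and proves the dimension bounds.

The cone $\UU$ is constructed in Section~\ref{sec:cone}.

In Section~\ref{sec:decay} we derive decay estimates from a \L ojasiewicz inequality. This inequality is proved in Section~\ref{sec:loj}, with the help of the one-dimensional solutions studied in Section~\ref{sec:1d}.

Sections~\ref{sec:unique} and~\ref{sec:measure} contain the proofs of Theorems~\ref{thm:unique} and~\ref{thm:structure}, and Appendix~\ref{sec:ex} gives an example of slow convergence.

\subsection{Notation}
We write $S:=\p B_1$, and $\|\cdot\|$ is always the norm of $L^2(S)$. In integrals over $S$, derivatives are tangential. We put $N:=n+2\ka-2$, $\La:=\ka(\ka+n-2)$ and
\begin{gather*}
\cM(\vv):=\int_{B_1}\big(|\D\vv|^2+2F(\vv)\big)-\ka\|\vv\|^2,\\
\cF(\vv):=\int_S\big(|\D\vv|^2-\La|\vv|^2+2F(\vv)\big),\qquad G(\vv):=-\Delta_S\vv-\La\vv+f(\vv).
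\end{gather*}
A cone $\bb$ is identified with its trace, so that $G(\bb)=0$ and $\cF(\bb)=N\cM(\bb)$. A compact set $K\subset B_1$ is fixed, and a constant is \emph{universal} if it depends only on the quantities listed in Theorem~\ref{thm:structure}. We use the elementary inequalities
\begin{equation}\label{eq:f}
\begin{split}
(f(\vv+\ww)-f(\vv))\cdot\ww&\ge c(|\vv|+|\ww|)^{q-1}|\ww|^2,\\
|f(\vv+\ww)-f(\vv)|&\le C(|\vv|+|\ww|)^{q-1}|\ww|.
\end{split}
\end{equation}

\section{Blowups and stratification}\label{sec:blowup}

The following facts are Theorems 1, 2, 5 and Lemmas 7, 8 of \cite{DJS}. The uniformity in (a) is shown at the start of the proof of Lemma 2 there.

\begin{proposition}[\cite{DJS}]\label{prop:DJS}
Let $\uu$ be an almost minimizer. There are universal constants $r_0,a_1,a_2,\e_0>0$ such that the following holds for $x\in K$ and $0<r\le r_0$.
\begin{enumerate}[\rm(a)]
\item $\|\uu\|_{C^{1,\al/2}(K)}$ is universally bounded. The bound is unchanged if $\la$ is multiplied by a constant in $(0,1]$.
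\item $W(x,r):=e^{a_1r^\al}\big(\cM(\uu_{x,r})+a_2r^\al\|\uu_{x,r}\|^2\big)$ satisfies
$$
r\p_rW(x,r)\ge\|r\p_r\uu_{x,r}+a_2r^\al\uu_{x,r}\|^2.
$$
For solutions of \eqref{eq:system} this also holds with $a_1=a_2=0$.
\item If $x\in\overline{\{|\uu|>0\}}$, then $\int_{B_1}(|\D\uu_{x,r}|^2+|\uu_{x,r}|^{q+1})\ge\e_0$.
\item If $x\in\Gamma(\uu)$ and $\uu(y)=O(|y-x|^\xi)$ for every $\xi<\ka$, then $x\in\Gamma^\ka(\uu)$. At points of $\Gamma^\ka(\uu)$ the rescalings $\uu_{x,r}$, $r\to0$, are precompact in $C^1_{\loc}(\R^n)$, and all their limits are cones.
\end{enumerate}
\end{proposition}

By (b), $W$ is universally bounded from above. Hence
\begin{equation}\label{eq:energy}
\int_{B_1}\big(|\D\uu_{x,r}|^2+2F(\uu_{x,r})\big)\le C(1+\|\uu_{x,r}\|^2),
\end{equation}
and (a) shows that
\begin{equation}\label{eq:C1}
\frac{\uu_{x,r}}{1+\|\uu_{x,r}\|}\quad\text{is universally bounded in $W^{1,2}(B_1)$ and in $C^{1,\al/2}_{\loc}(B_1)$.}
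\end{equation}
Freezing the coefficient and using \eqref{eq:energy}, we also get
\begin{equation}\label{eq:almost}
\cM(\uu_{x,r})\le\cM(\zz)+Cr^\al(1+\|\uu_{x,r}\|^2)\qquad\text{if $\zz=\uu_{x,r}$ on $S$.}
\end{equation}
We put $\Theta(x):=W(x,0+)$. For $x\in\Gamma^\ka(\uu)$, this is the value of $\cM$ on every blowup.

\begin{lemma}[Compactness]\label{lem:compact}
Let $\uu^j$ be almost minimizers bounded in $W^{1,2}(B_1)$, let $x_j\in K$, $r_j\to0$, and $\vv_j:=\uu^j_{x_j,r_j}$. Along a subsequence, one of the following holds.
\begin{enumerate}[\rm(i)]
\item $\|\vv_j\|\to\infty$, and $\vv_j/\|\vv_j\|$ converges in $C^1_{\loc}(B_1)$ to a nonzero harmonic map $\vv$.
\item $\|\vv_j\|$ is bounded, and $\vv_j$ converges in $C^1_{\loc}(B_1)$ to a solution $\vv$ of \eqref{eq:system}. Limits in $B_1$ of points of $\Gamma(\vv_j)$ belong to $\Gamma(\vv)$.
\end{enumerate}
Moreover, if $x\in\Gamma(\uu)\setminus\Gamma^\ka(\uu)$, then $\|\uu_{x,r}\|\to\infty$ as $r\to0$.
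\end{lemma}

\begin{proof}
The convergence follows from \eqref{eq:C1}. In case (i), $\|\vv\|=1$ because the trace operator is compact. To identify the equation, compare $\vv_j$ with compactly supported perturbations and pass to the limit. In case (i) the potential acquires the factor $\|\vv_j\|^{q-1}\to0$. The assertion on $\Gamma(\vv)$ follows from (c).

Suppose that $x\in\Gamma(\uu)$ and $\liminf_{r\to0}\|\uu_{x,r}\|<\infty$. Then $\Theta(x)>-\infty$, and (b) gives
$$
\int_0^{r_0}\big\|r\p_r(e^{a_2r^\al/\al}\uu_{x,r})\big\|^2\frac{dr}r<\infty.
$$
By Cauchy--Schwarz, $\|\uu_{x,r}\|\le C|\log r|^{1/2}$. Now \eqref{eq:C1} and (d) yield $x\in\Gamma^\ka(\uu)$.
\end{proof}

Let $\Sigma^k$ be the set of points of $\Gamma^\ka(\uu)$ at which no blowup is translation invariant along a subspace of dimension $k+1$. In particular $\Sigma^{-1}=\emptyset$.

\begin{lemma}\label{lem:dim}
We have $\dim_\cH\Sigma^k\le k$ for $k\ge0$, and $\dim_\cH\Sigma\le n-2$.
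\end{lemma}

\begin{proof}
For a cone $\bb$, the function $s\mapsto\cM(\bb_{y,s})$ is nondecreasing and tends to $\cM(\bb)$ as $s\to\infty$. If its limit at $0$ is at least $\cM(\bb)$, then $\bb$ is homogeneous about both $0$ and $y$, hence invariant in the direction $y$. By compactness, for $x\in\Sigma^k$ and $\e>0$ there is therefore $\de>0$ such that, for all $r<\de$, the set
$$
\{y\in\Gamma^\ka(\uu)\cap B_r(x):\Theta(y)\ge\Theta(x)-\de\}
$$
lies within $\e r$ of a $k$-plane through $x$. Almgren's covering argument \cite{Whi} then gives $\dim_\cH\Sigma^k\le k$.

We have $\Sigma=\Sigma^{n-2}\cup Z$ with $Z:=\Gamma(\uu)\setminus(\Gamma^\ka(\uu)\cup\cN)$. Suppose $\cH^s(Z)>0$ for some $s>n-2$. Then there are $x\in Z$ and $r_j\to0$ with $\cH^s_\infty(Z\cap B_{r_j/2}(x))\ge cr_j^s$. The sequence $\uu_{x,r_j}$ falls under case (i) of Lemma~\ref{lem:compact}, and $C^1$ convergence gives $\cH^s_\infty(\{\vv=0,\D\vv=0\})>0$. This is impossible for a nonzero harmonic map.
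\end{proof}

\begin{lemma}\label{lem:planar}
Let $\bb$ be a cone in $\R^2$. If $\bb$ and $\D\bb$ vanish at a point of $S$, then $\bb$ is a half-space or a two-plane solution. Otherwise $\bb$ has finitely many zeros on $S$.
\end{lemma}

\begin{proof}
On the circle, $\bb''+\ka^2\bb=f(\bb)$. Thus $\bb\wedge\bb'$ and $|\bb'|^2+\ka^2|\bb|^2-2F(\bb)$ are constant. In the first case both vanish. On each component of $\{\bb\ne0\}$ we then have $\bb=\rho\ee$, with $\rho>0$ and $\ee$ a constant unit vector. At a maximum point $\vp_0$ of $\rho$, the relation $\ka^2\rho^2=2F(\rho)$ gives $\rho=\be$. Uniqueness for the ODE yields $\rho=H(\cos(\vp-\vp_0))$, so each component is a half circle. In the second case all zeros are simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}{\rm(i)}]
Let $x$ be as in the statement. Every limit in Lemma~\ref{lem:compact} of rescalings at $x$ vanishes on a set of positive measure. This excludes case (i), so $x\in\Gamma^\ka(\uu)$. By Lemma~\ref{lem:planar}, a blowup depending on only two variables would be a half-space solution. As $x\notin\cR$, we get $x\in\Sigma^{n-3}$, and Lemma~\ref{lem:dim} applies.
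\end{proof}

\section{A singular cone with a dead core}\label{sec:cone}

We take the cone of least energy among those that wind once around an axis. We show that it is not the straight vortex, and that its Morse index forces it to be monotone along the axis.

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}{\rm(ii)}]
Identify $\R^2$ with $\C$ and write $z=se^{i\vp}$. On $S$ let $s=\sin t$ and $y=\cos t$, with $0\le t\le\pi$. Let $X$ be the space of maps $\rho(t)e^{i\vp}\in W^{1,2}(S;\C)$ with $\rho$ real.

\medskip\noindent\emph{Step 1.} Consider the quotient
\begin{equation}\label{eq:quotient}
\|\cc\|_{L^{q+1}(S)}^{-2}\int_S\big(\La|\cc|^2-|\D\cc|^2\big),\qquad\cc\in X\setminus\{0\}.
\end{equation}
It is positive at $\cc=z$, since $\La>2$. A maximizing sequence with $\|\cc\|=1$ is thus bounded in $W^{1,2}$, and a maximizer $\cc=\rho e^{i\vp}$ exists. We may take $\rho\ge0$. After multiplying $\cc$ by a constant, the Euler--Lagrange equation says that $G(\cc)$ annihilates $X$. Since $G(\cc)$ has the same symmetry as $\cc$, it vanishes. So $\cc$ is the trace of a cone $\UU=p(s,y)e^{i\vp}\in C^2(\R^3)$, with $p\ge0$.

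On any cone in $X$, the quotient \eqref{eq:quotient} equals $\|\cc\|_{L^{q+1}}^{q-1}$. Hence $\UU$ has the least $L^{q+1}(S)$ norm among these cones. At a zero of $\rho$ in $(0,\pi)$ we have $\rho'=0$, so restricting $\rho$ to one component of $\{\rho>0\}$ produces another cone. Therefore $\{\rho>0\}$ is a single interval $(t_1,t_2)$.

In $\{p>0\}$ we have $p_{ss}+p_s/s+p_{yy}-p/s^2=p^q$. Differentiation gives
\begin{equation}\label{eq:jacobi}
\cL p_y=0,\qquad\cL p_s=\frac{p_s}{s^2}-\frac{2p}{s^3},\qquad\text{where }\cL:=\p_{ss}+\frac1s\p_s+\p_{yy}-\frac1{s^2}-qp^{q-1}.
\end{equation}

\medskip\noindent\emph{Step 2.} For Lipschitz functions $\psi$ with compact support in $(t_1,t_2)$, put
$$
I(\psi):=\int_0^\pi\Big(\psi'^2+\big(\sin^{-2}t+q\rho^{q-1}-\La\big)\psi^2\Big)\sin t\,dt.
$$
The second variation of \eqref{eq:quotient} gives $I(\psi)\ge0$ whenever $\int\rho^q\psi\sin t\,dt=0$. Hence
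\begin{equation}\label{eq:index}
\text{$I$ is not negative definite on any two-dimensional space.}
\end{equation}
Suppose now that $\psi\not\equiv0$ is the trace on $(t',t'')\subset(t_1,t_2)$ of a solution of $\cL\psi=0$ that is homogeneous of degree $d\in(0,\ka)$. Suppose also that $\psi$ vanishes at least linearly at $t'$ and $t''$. For a cutoff function $\chi$ supported in $(t',t'')$, integration by parts gives
\begin{equation}\label{eq:cut}
I(\chi\psi)=\int\Big(\chi'^2-\big(\La-d(d+1)\big)\chi^2\Big)\psi^2\sin t\,dt.
\end{equation}
This is negative when $\chi$ is a standard cutoff sufficiently close to $1$.

The only cone in $X$ with $p\ge0$ and $p_y\equiv0$ is $\bb=\be_1s^\ka e^{i\vp}$, where $\be_1^{q-1}=\ka^2-1$. For this cone, $\cL$ annihilates $s^\mu$ and $ys^\mu$, where
$$
\mu^2=1+q(\ka^2-1)=(\ka-1)^2-q,\qquad\text{so that}\quad1<\mu<\ka-1.
$$
Both functions have degree less than $\ka$, and they have opposite parity in $y$. With an even cutoff, \eqref{eq:cut} shows that \eqref{eq:index} fails for $\bb$. So $\bb$ is not a maximizer, and
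\begin{equation}\label{eq:less}
\|\UU\|_{L^{q+1}(S)}<\|\bb\|_{L^{q+1}(S)}.
\end{equation}

\medskip\noindent\emph{Step 3.} The trace $\psi$ of $p_y$ is $C^1$, vanishes at $t_1$ and $t_2$, and is not identically zero. If it changed sign, then \eqref{eq:cut} with $d=\ka-1$, applied on two of its nodal intervals, would contradict \eqref{eq:index}. After a reflection we may thus assume $p_y\ge0$. Then $t_1=0$, and $\psi>0$ in $(0,t_2)$ by uniqueness for the linear ODE.

As $T\to\infty$, the solutions $\UU(z,y-T)$ decrease in modulus. They converge in $C^1_{\loc}$ to a $\ka$-homogeneous solution independent of $y$, which is $0$ or $\bb$. The limit $\bb$ would imply $|\UU|\ge|\bb|$, against \eqref{eq:less}. So the limit is $0$. By Proposition~\ref{prop:DJS}(c), $\UU$ vanishes near $(0,-T)$ for large $T$. This means that $t_2<\pi$.

\medskip\noindent\emph{Step 4.} It remains to prove $t_2>\pi/2$. Let $\zeta$ be the trace of $p_s$, and suppose that $(t',t'')$ is a component of $\{\zeta<0\}$. The Wronskian $\sin t\,(\zeta'\psi-\zeta\psi')$ is nonpositive at $t'$ and nonnegative at $t''$. Its derivative is $\sin t\,\psi\,\cL p_s$, which is negative on $(t',t'')$ by \eqref{eq:jacobi}. This contradiction shows that $p_s\ge0$, and hence $t_2\ge\pi/2$.

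Assume $t_2=\pi/2$. Near $t_2$ we have $|(\sin t\,\rho')'|\le C\rho^q$. Integrating twice gives $\max_{[t,t_2]}\rho\le C(t_2-t)^2\max_{[t,t_2]}\rho^q$, so $p\le Cy_+^\ka$. As $s\to\infty$, the function $p(s,\cdot)$ therefore increases to a solution of $g''=g^q$ that is positive exactly for $y>0$. This solution is $H$. Thus $\rho\le h:=H(\cos t)$, and
$$
\big(\sin t\,(\rho'h-\rho h')\big)'=\sin t\,\rho h\big(\rho^{q-1}-h^{q-1}+\sin^{-2}t\big)>0\quad\text{in }(0,\pi/2).
$$
This is impossible, since the differentiated expression vanishes at both endpoints.

The zero set of $\UU$ has the stated form, with $a=-\cot t_2>0$. After adding $n-3$ variables and $m-2$ zero components, we obtain a minimizer for which all points of $\{0\}\times\R^{n-3}$ belong to the set in (i).
\end{proof}

\section{Energy decay estimates}\label{sec:decay}

\begin{definition}[\L ojasiewicz inequality]
Let $0<\si<1$. A cone $\bb$ satisfies $(L_\si)$ if there are $C,\de>0$ such that
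$$
|\cF(\vv)-\cF(\bb)|\le C\|G(\vv)\|^{1+\si}
$$
for all $\vv\in W^{2,2}(S)$ with $\|\vv-\bb\|+\|G(\vv)\|\le\de$. It satisfies $(L^+)$ if, in addition, $\cF(\vv)-\cF(\bb)\le C\|G(\vv)\|^2$ for these $\vv$.
\end{definition}

In this section $\bb$ satisfies $(L_\si)$, we put $p:=2/(1+\si)\in(1,2)$, and constants may also depend on $\bb$. That a \L ojasiewicz inequality yields a logarithmic epiperimetric inequality was shown in \cite{CSV} by means of a gradient flow. Its use on both sides of the critical energy comes from \cite{ESV}. Since $\cF+\La\|\cdot\|^2$ is convex, one implicit time step of the flow will be enough.

If $\zz(r\omega)=r^\ka\cc_r(\omega)$ for $\omega\in S$, then an integration by parts in $r$ gives
\begin{equation}\label{eq:slice}
\cM(\zz)=\int_0^1\big(\cF(\cc_r)+\|r\p_r\cc_r\|^2\big)r^{N-1}dr.
\end{equation}

\begin{lemma}[Epiperimetric inequality]\label{lem:epi}
There is $\de_0>0$ with the following property. If $\cc\in W^{1,2}(S)$ and $\|\cc-\bb\|\le\de_0$, then there are $D\ge0$ and $\zz\in W^{1,2}(B_1)$ with trace $\cc$ such that
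$$
N\cM(\zz)\le\cF(\cc)-\frac D{2(N+1)},\qquad|\cF(\cc)-\cF(\bb)|\le C(D+D^{1/p}).
$$
Under $(L^+)$ we also have $\cF(\cc)-\cF(\bb)\le CD$.
\end{lemma}

\begin{proof}
Let $A:=2(N+1)(\La+1)$, and let $\vv$ minimize $\cF(\vv)+A\|\vv-\cc\|^2$. Then $G(\vv)=A(\cc-\vv)$, so $\vv\in W^{2,2}(S)$, and
$$
D:=\cF(\cc)-\cF(\vv)\ge A\|\cc-\vv\|^2=A^{-1}\|G(\vv)\|^2.
$$
Testing $G(\vv)-G(\bb)=A(\cc-\vv)$ with $\vv-\bb$ gives $(A-\La)\|\vv-\bb\|\le A\|\cc-\bb\|$. So the \L ojasiewicz inequality applies to $\vv$ when $\de_0$ is small, and the bounds on $\cF(\cc)-\cF(\bb)$ follow.

Take $\zz=r^\ka\cc_r$ with $\cc_r=r\cc+(1-r)\vv$. By convexity of $\cF+\La\|\cdot\|^2$,
$$
\cF(\cc_r)+\|r\p_r\cc_r\|^2\le\cF(\cc)-(1-r)D+(\La+1)\|\cc-\vv\|^2.
$$
The last term is at most $D/(2N+2)$, and \eqref{eq:slice} completes the proof.
\end{proof}

\begin{lemma}\label{lem:decay}
For every $\e>0$ there is $\eta>0$ with the following property. Let $\uu$ be an almost minimizer, $x\in\Gamma(\uu)\cap K$ and $0\le r_1<r_2\le\eta$. Assume that
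$$
\|\uu_{x,r_2}-\bb\|\le\eta,\qquad|W(x,r)-\cM(\bb)|\le\eta\quad\text{for }r_1<r\le r_2.
$$
Then $\|\uu_{x,r}-\bb\|\le\e$ for $r_1<r\le r_2$.

If moreover $r_1=0$ and $\Theta(x)=\cM(\bb)$, then the blowup $\bb_x$ at $x$ is unique, and
$$
\|\uu_{x,r}-\bb_x\|\le C\big(\log(r_2/r)\big)^{-\si/(1-\si)}.
$$
Under $(L^+)$ the right-hand side can be replaced by $C(r/r_2)^\gamma$ for some $\gamma>0$.
\end{lemma}

\begin{proof}
Let $\cc_r$ be the trace of $\uu_{x,r}$ and let $w(r):=\cM(\uu_{x,r})$. By \eqref{eq:slice} and scaling,
$$
rw'=\cF(\cc_r)-Nw+\|r\p_r\cc_r\|^2.
$$
Consider an interval of radii on which $\|\cc_r-\bb\|\le\de_0$. There \eqref{eq:almost} and Lemma~\ref{lem:epi} give $\cF(\cc_r)-Nw\ge cD-C_1r^\al$. Put
$$
Y:=\cF(\cc_r)-Nw+2C_1r^\al,\qquad e(r):=w(r)-\cM(\bb)+\frac{2C_1}\al r^\al.
$$
Each of $D$, $r^\al$ and $|\cF(\cc_r)-Nw|$ is at most $CY$. Hence $|e|\le C(Y+Y^{1/p})$. As $e$ is bounded, we obtain
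\begin{equation}\label{eq:ode}
re'=Y+\|r\p_r\cc_r\|^2\ge c|e|^p+\|r\p_r\cc_r\|^2.
\end{equation}
In particular $e$ is strictly increasing, and $\|\p_r\cc_r\|\le C|e|^{-p/2}e'$ wherever $e\ne0$. Since $p<2$, integration yields
\begin{equation}\label{eq:length}
\|\cc_r-\cc_{r'}\|\le C\big(|e(r)|^{1-p/2}+|e(r')|^{1-p/2}\big)
\end{equation}
for $r,r'$ in the interval. By hypothesis, $|e|\le C\eta^\al$ on its intersection with $(r_1,r_2]$. A continuity argument starting at $r_2$ now proves the first assertion.

If $r_1=0$ and $\Theta(x)=\cM(\bb)$, then $e(0+)=0$ and $e>0$. From \eqref{eq:ode} we get $e(r)\le C(\log(r_2/r))^{-1/(p-1)}$, and \eqref{eq:length} gives convergence at the stated rate. Under $(L^+)$ we also have $e\le CY\le Cre'$, so $e$ decays like a power.
\end{proof}

\section{One-dimensional solutions}\label{sec:1d}

A solution of $\Psi''=f(\Psi)$ on $\R$ has the two first integrals
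$$
E:=|\Psi'|^2-2F(\Psi),\qquad J:=|\Psi\wedge\Psi'|.
$$
Let $\ee_1,\ee_2$ be unit vectors forming an angle $\vt$. We look for a solution asymptotic to the overlapping profiles $\kk_1(t):=H(1+t)\ee_1$ and $\kk_2(t):=H(1-t)\ee_2$.

\begin{lemma}\label{lem:1d}
There is a solution $\Psi=\kk_1+\kk_2+R$ of $\Psi''=f(\Psi)$ with the following properties, where $C=C(q)$.
\begin{enumerate}[\rm(a)]
\item $|R^{(j)}(t)|\le C(1+|t|)^{2-\ka-j}$ for $j=0,1,2$.
\item $E$ and $J$ are continuous functions of $\vt\in[0,\pi]$ with no common zero, and $E$ has the sign of $\vt-\vt_*$.
\item The function
$$
\Phi:=|R'|^2+2\big[F(\Psi)-F(\kk_1)-F(\kk_2)-f(\kk_1)\cdot\kk_2-(f(\kk_1)+f(\kk_2))\cdot R\big]
$$
satisfies $|\Phi|\le C(1+|t|)^{2-2\ka}$ and $\int_\R\Phi=2E/(2\ka-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} We work in $\R^2=\C$. For $0\le\omega\le\pi/2$, solve the equation with $\Psi(0)=\cos\omega$ and $\Psi'(0)=i\sin\omega$. Then
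$$
E=\sin^2\omega-2F(\cos\omega),\qquad J=\sin\omega\cos\omega,
$$
and these never vanish together. The solution is global because $f$ is sublinear. It is also unique. For $\omega<\pi/2$ its real part stays above $\cos\omega$, and for $\omega=\pi/2$ it is determined by $J=0$ and $E=1$. Hence it depends continuously on $\omega$, and $\Psi(-t)=\overline{\Psi(t)}$. For $t\ge0$ both components are nonnegative and convex. We may thus write $\Psi=H(\xi)e^{i\vp}$ with $0\le\vp\le\pi/2$, and $\xi\to\infty$ as $t\to\infty$, uniformly in $\omega$.

The first integrals give
$$
\xi'^2=1+\frac E{\ka^2\be^2}\xi^{2-2\ka}+O(\xi^{2-4\ka}),\qquad\vp'=JH(\xi)^{-2}.
$$
As $2\ka-2>1$, the limits $h:=\lim_{t\to\infty}(\xi-t)$ and $\vp_\infty:=\lim_{t\to\infty}\vp$ exist and are continuous in $\omega$. With $s=t+h$ we find
$$
\xi'=1+\frac E{2\ka^2\be^2}s^{2-2\ka}+O(s^{4-4\ka}),\qquad\vp_\infty-\vp=O(s^{1-2\ka}).
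$$
Put $\ee_1=e^{i\vp_\infty}$ and $\ee_2=e^{-i\vp_\infty}$. For a bounded constant $A$, it follows that
\begin{equation}\label{eq:asym}
\Psi\cdot\ee_1=H(s)+As^{2-\ka}+O(s^{4-3\ka}),\qquad\Psi\cdot i\ee_1=O(s^{1-\ka}).
\end{equation}
These expansions are uniform in $\omega$ and may be differentiated once.

\medskip\noindent\emph{Step 2.} For any two solutions, $|\Psi_1-\Psi_2|^2$ is convex, by monotonicity of $f$. So two solutions whose difference tends to $0$ at $\pm\infty$ coincide. If $h\le0$, then $H(h+t)\ee_1+H(h-t)\ee_2$ is a solution, and it equals $\Psi$ because $\ka>2$. But it has $E=J=0$. Hence $h>0$.

Replacing $\Psi$ by $h^{-\ka}\Psi(h\,\cdot)$, we arrange that $h=1$. This multiplies $E$ and $J$ by positive continuous functions of $\omega$. Now \eqref{eq:asym} gives (a) for $j=0,1$, and the equation together with \eqref{eq:f} gives it for $j=2$.

The angle $\vt=2\vp_\infty$ equals $0$ at $\omega=0$ and $\pi$ at $\omega=\pi/2$. In these two cases $\Psi$ takes values in a line, which covers $m=1$. By the uniqueness just observed, $\vt$ determines the normalized solution. It therefore determines the scale invariant ratio $|\Psi'(0)|^2/F(\Psi(0))$, and so $\omega$. Thus $\omega\mapsto\vt$ is an increasing homeomorphism onto $[0,\pi]$. An isometric embedding in $\R^m$ then realizes any pair $\ee_1,\ee_2$.

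As $\omega$ increases, $E$ changes sign once, from negative to positive. When $E=0$, the modulus $\rho=|\Psi|$ satisfies $\rho'^2=J^2\rho^{-2}((\rho/\rho(0))^{q+3}-1)$. Hence
$$
\vt=2\int_1^\infty\frac{dx}{x\sqrt{x^{q+3}-1}}=\frac{2\pi}{q+3},
$$
which proves (b).

\medskip\noindent\emph{Step 3.} The bound on $\Phi$ follows from (a) and \eqref{eq:f}. Write $\ell(\Psi):=|\Psi'|^2+2F(\Psi)$. Direct computation gives
\begin{gather*}
\Phi=\ell(\Psi)-\ell(\kk_1)-\ell(\kk_2)-2\big(\kk_1'\cdot\kk_2+(\kk_1'+\kk_2')\cdot R\big)',\\
(2\ka-1)\ell(\Psi)=2\ka(\Psi\cdot\Psi')'-E.
\end{gather*}
The second identity also holds for $\kk_1$ and $\kk_2$, with $E=0$. By symmetry, for $T>1$,
$$
\int_{-T}^T\Phi=-\frac{2ET}{2\ka-1}+2\Big[\frac{2\ka}{2\ka-1}\big(\kk_1\cdot R'+\kk_1'\cdot R+R\cdot R'\big)-2\kk_1'\cdot R\Big](T).
$$
By \eqref{eq:asym}, the bracket equals $B(T+1)+O(T^{3-2\ka})$ for a constant $B$. The left-hand side converges as $T\to\infty$. So $B=E/(2\ka-1)$, and the limit is $2B$.
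\end{proof}

\section{The \L ojasiewicz inequality at two-plane solutions}\label{sec:loj}

\begin{theorem}\label{thm:loj}
A two-plane solution with angle $\vt$ satisfies $(L_\si)$ with $\si=1/(4\ka-2)$. If $\vt\ne\vt_*$, one may take $\si=1/(2\ka-2)$. If $\vt<\vt_*$, then $(L^+)$ holds. Half-space solutions satisfy $(L_\si)$ for every $\si$, as well as $(L^+)$.
\end{theorem}

We begin with the linearization. Let $\vv,\VV\in W^{2,2}(S)$ and $\ww=\vv-\VV$. By \eqref{eq:f} and the convexity of $\cF+\La\|\cdot\|^2$,
\begin{gather}
\int_S\big(|\D\ww|^2+c(|\VV|+|\ww|)^{q-1}|\ww|^2\big)\le\La\|\ww\|^2+\|G(\vv)-G(\VV)\|\|\ww\|,\label{eq:test}\\
|\cF(\vv)-\cF(\VV)|\le\La\|\ww\|^2+2\big(\|G(\vv)\|+\|G(\VV)\|\big)\|\ww\|.\label{eq:Fdiff}
\end{gather}

\begin{lemma}\label{lem:lin}
Let $\bb$ be a cone. Suppose that $\VV_j\to\bb$ uniformly on $S$, that $\ww_j=\vv_j-\VV_j$ is nonzero and tends to $0$ in $L^2$, and that $\|G(\vv_j)-G(\VV_j)\|=o(\|\ww_j\|)$. Then a subsequence of $\ww_j/\|\ww_j\|$ converges in $L^2$ to a map $\phi\in W^{1,2}(S)$ with $\|\phi\|=1$. This map vanishes a.e.\ on $\{\bb=0\}$ and solves
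\begin{equation}\label{eq:lin}
-\Delta_S\phi+Df(\bb)\phi=\La\phi\quad\text{in }\{\bb\ne0\}.
\end{equation}
If $\bb=H(x\cdot\nu)\ee$ on $\{x\cdot\nu>0\}$, then on this hemisphere $\phi$ is a derivative of $H(x\cdot\nu)\ee$ with respect to the pair of unit vectors $(\nu,\ee)$.
\end{lemma}

\begin{proof}
By \eqref{eq:test}, $\phi_j:=\ww_j/\|\ww_j\|$ is bounded in $W^{1,2}$. We may assume that $\phi_j\to\phi$ and $\ww_j\to0$ in $L^2$ and a.e. Fatou's lemma in \eqref{eq:test} gives $\phi=0$ a.e.\ on $\{\bb=0\}$ and $\int_{\{\bb\ne0\}}|\bb|^{q-1}|\phi|^2<\infty$. On compact subsets of $\{\bb\ne0\}$, the quotients $(f(\vv_j)-f(\VV_j))/\|\ww_j\|$ are bounded by $C|\phi_j|$ and converge a.e.\ to $Df(\bb)\phi$. This proves \eqref{eq:lin}.

For the last assertion take $x\cdot\nu=x_n$. The components of $\phi$ solve $L_a\psi=\La\psi$ on $S^+:=S\cap\{x_n>0\}$, where
$$
L_a:=-\Delta_S+a(a-1)x_n^{-2}.
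$$
Here $a=\ka-1$ for the component along $\ee$, and $a=\ka$ for the others. The components lie in the form domain $\{\psi\in W^{1,2}(S^+):\psi/x_n\in L^2\}$, in which $C_c^\infty(S^+)$ is dense.

Let $X_k$ be the space of functions $x_n^aP(x')$, with $P$ a polynomial of degree at most $k$ in $x'=(x_1,\dots,x_{n-1})$. Since $a>1$, these spaces lie in the form domain, and their union is dense in $L^2(S^+)$. For $P$ homogeneous of degree $k$,
$$
L_a(x_n^aP)=(a+k)(a+k+n-2)x_n^aP-x_n^a\Delta P.
$$
As $L_a$ is symmetric, its eigenspaces are $X_k\ominus X_{k-1}$. The eigenvalue $\La$ corresponds to $a+k=\ka$. Hence $\phi$ is a combination of the maps $x_n^{\ka-1}x_i\ee$ with $i<n$ and $x_n^\ka\ee'$ with $\ee'\perp\ee$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loj}]
Let $\bb$ be a two-plane solution, put $\e:=\|G(\vv)\|$, and assume that $\|\vv-\bb\|+\e$ is small.

\medskip\noindent\emph{Step 1.} We construct an approximate solution. For parameters near those of $\bb$, the sums
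$$
\hh_1+\hh_2,\qquad\hh_i=H(x\cdot\nu_i)\ee_i,
$$
form a $C^1$ submanifold of $L^2(S)$. Let $\hh_1+\hh_2$ be a point of it nearest to $\vv$. Then $\vv-\hh_1-\hh_2$ is orthogonal to the tangent space there. The number $\theta:=|\nu_1+\nu_2|/2$ is small, and in suitable coordinates
$$
x\cdot\nu_1=h+t,\qquad x\cdot\nu_2=h-t,\qquad\text{where }h:=\theta x_1,\quad t:=\sqrt{1-\theta^2}\,x_n.
$$
Let $\Psi,R,\Phi,E,J$ be given by Lemma~\ref{lem:1d} for $\ee_1,\ee_2$. Define the $\ka$-homogeneous map
$$
\VV:=\hh_1+\hh_2+\PP,\qquad\PP:=\begin{cases}h^\ka R(t/h),&h>0,\\0,&h\le0.\end{cases}
$$
By Lemma~\ref{lem:1d}(a), the derivatives of $\PP$ of order $j\le2$ in $(h,t)$ are bounded by $Ch_+^{\ka-j}$. In particular $\VV\in C^2$. For $h>0$ we have $\VV=h^\ka\Psi(t/h)$, and for $h\le0$ the two halves do not overlap. Thus $\VV_{tt}=f(\VV)$ everywhere, and
$$
\Delta\VV-f(\VV)=\theta^2(\VV_{hh}-\VV_{tt})=\theta^2(\PP_{hh}-\PP_{tt}).
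$$
Since $|h|\le\theta$ on $S$, we conclude that
\begin{equation}\label{eq:res}
|\PP|+|G(\VV)|\le C\theta^\ka\quad\text{on }S.
\end{equation}

\medskip\noindent\emph{Step 2.} We claim that $\ww:=\vv-\VV$ satisfies $\|\ww\|\le C(\e+\theta^\ka)$. Otherwise there is a sequence $\vv_j\to\bb$ with $\e_j+\theta_j^\ka=o(\|\ww_j\|)$. By \eqref{eq:res}, Lemma~\ref{lem:lin} applies, and the limit $\phi$ is tangent to the submanifold at $\bb$. But $\ww_j+\PP_j$ is normal to the submanifold and $\|\PP_j\|=o(\|\ww_j\|)$, so $\phi$ is also normal. This contradicts $\|\phi\|=1$. From \eqref{eq:test} and \eqref{eq:Fdiff} we now get
\begin{equation}\label{eq:w}
\|\ww\|_{W^{1,2}}^2+\int_S(|\VV|+|\ww|)^{q-1}|\ww|^2+|\cF(\vv)-\cF(\VV)|\le C(\e^2+\theta^{2\ka}).
\end{equation}

If $\bb$ is instead a half-space solution, we take for $\VV$ a nearest half-space solution. The same argument gives $|\cF(\vv)-\cF(\bb)|\le C\e^2$, which settles that case.

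\medskip\noindent\emph{Step 3.} We compute $\cF(\VV)$. We have $\cF(\hh_1)+\cF(\hh_2)=\cF(\bb)$ and $G(\hh_i)=0$. Also $|\D\PP|^2-\La|\PP|^2=|\PP_t|^2+O(\theta^{2\ka})$ on $S$. Expanding the quadratic part of $\cF$ and using $G(\hh_i)=0$ in the mixed terms, we find
$$
\cF(\VV)-\cF(\bb)=\int_{S\cap\{h>0\}}h^{2\ka-2}\Phi(t/h)+O(\theta^{2\ka}).
$$
The integrand is a homogeneous function of $(x_1,x_n)$. So the integral is a fixed positive multiple of the one over the unit circle in these two variables. With $\tau=t/h$ and $\theta':=\theta/\sqrt{1-\theta^2}$, the latter equals
$$
\theta^{2\ka-2}\theta'\int_\R(1+\theta'^2\tau^2)^{-\ka}\Phi(\tau)\,d\tau=\theta^{2\ka-1}\int_\R\Phi+O(\theta^{2\ka}).
$$
Here we used $\int|\tau\Phi|\le C$, which holds because $\ka>2$. Lemma~\ref{lem:1d}(c) and \eqref{eq:w} yield, with $c_0=c_0(n,q)>0$,
\begin{equation}\label{eq:expansion}
\cF(\vv)-\cF(\bb)=c_0E\theta^{2\ka-1}+O(\theta^{2\ka}+\e^2).
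\end{equation}

\medskip\noindent\emph{Step 4.} We claim that
\begin{equation}\label{eq:flux}
|E|\theta^{2\ka-2}\le C\e+C\theta^{2\ka-3/2},\qquad J\theta^{2\ka-1}\le C\e+C\theta^{2\ka-1/2}.
\end{equation}
Both are trivial if $\e\ge\theta^\ka$, so assume $\e<\theta^\ka$.

Let $\chi:=\chi_0(x_n/\theta)$, where $\chi_0$ is smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Let $Y:=x_1\p_n-x_n\p_1$, and let $Z:=\D\chi\cdot\D$ be differentiation along the tangential gradient of $\chi$. Choose an antisymmetric matrix $A$ of operator norm at most $1$ with $\Psi'\cdot A\Psi=J$. Since $Y$ and $A$ generate symmetries of $\cF$, integration by parts gives
\begin{align*}
\int_S\chi\,G(\vv)\cdot Y\vv&=I_1(\vv):=\int_S\Big(Z\vv\cdot Y\vv-\tfrac12(Y\chi)\big(|\D\vv|^2-\La|\vv|^2+2F(\vv)\big)\Big),\\
\int_S\chi\,G(\vv)\cdot A\vv&=I_2(\vv):=\int_SZ\vv\cdot A\vv.
\end{align*}
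As $\vv$ is bounded in $W^{1,2}$, we have $|I_1(\vv)|+|I_2(\vv)|\le C\e$.

The integrands of $I_1$ and $I_2$ are supported in the strip $T:=S\cap\{|x_n|\le\theta\}$, whose measure is $O(\theta)$. On $T$ we have $|\D\chi|\le C/\theta$, $|\VV|\le C\theta^\ka$ and $|\VV_t|+|\VV_h|\le C\theta^{\ka-1}$. Hence, on $T$,
\begin{gather*}
Z\VV=\theta^{-1}\chi_0'\,(\VV_t+O(\theta^\ka)),\qquad Y\VV=x_1\VV_t+O(\theta^\ka),\\
Y\chi=\theta^{-1}\chi_0'\,x_1,\qquad|\D\VV|^2=|\VV_t|^2+O(\theta^{2\ka}).
\end{gather*}
Moreover, $|\VV_t|^2-2F(\VV)=Eh_+^{2\ka-2}$ and $\VV_t\cdot A\VV=Jh_+^{2\ka-1}$. Therefore
\begin{equation}\label{eq:IV}
I_1(\VV)=\tfrac12kE\theta^{2\ka-2}+O(\theta^{2\ka-1}),\qquad I_2(\VV)=kJ\theta^{2\ka-1}+O(\theta^{2\ka}),
\end{equation}
where $k:=\theta^{-1}\int_S\chi_0'(x_n/\theta)(x_1)_+^{2\ka-1}\ge c>0$.

It remains to compare $\vv$ with $\VV$ on $T$. By \eqref{eq:w} and the trace inequality on the spheres $S\cap\{x_n=\text{const}\}$,
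$$
\|\D\ww\|\le C\theta^\ka,\qquad\|\ww\|_{L^2(T)}\le C\theta^{\ka+1/2}.
$$
The weighted term in \eqref{eq:w} gives
$$
\int_{T\cap\{|\ww|\le\theta^\ka\}}|\ww|^2\le C\theta^{2\ka+2},\qquad\int_{T\cap\{|\ww|>\theta^\ka\}}|\ww|^{q+1}\le C\theta^{2\ka}.
$$
Since $\ka q=\ka-2$, these imply
$$
\int_T|\ww|\le C\theta^{\ka+3/2},\qquad\int_T|F(\vv)-F(\VV)|\le C\theta^{\ka-2}\int_T|\ww|+C\theta^{2\ka}\le C\theta^{2\ka-1/2}.
$$
Consequently,
\begin{align*}
|I_1(\vv)-I_1(\VV)|&\le\frac C\theta\int_T\big(\theta^{\ka-1}|\D\ww|+|\D\ww|^2+\theta^\ka|\ww|+|\ww|^2+|F(\vv)-F(\VV)|\big)\\
&\le C\theta^{2\ka-3/2},\\
|I_2(\vv)-I_2(\VV)|&\le\frac C\theta\int_T\big(\theta^{\ka-1}|\ww|+\theta^\ka|\D\ww|+|\ww||\D\ww|\big)\le C\theta^{2\ka-1/2}.
\end{align*}
Together with \eqref{eq:IV}, this proves \eqref{eq:flux}.

\medskip\noindent\emph{Step 5.} By Lemma~\ref{lem:1d}(b), $|E|+J\ge c>0$. Multiply the first inequality in \eqref{eq:flux} by $\theta$ and add the second. As $\theta$ is small, we obtain $\theta^{2\ka-1}\le C\e$. Then \eqref{eq:expansion} and \eqref{eq:flux} give
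$$
|\cF(\vv)-\cF(\bb)|\le C\big(\theta\e+\theta^{2\ka-1/2}+\e^2\big)\le C\e^{1+1/(4\ka-2)}.
$$
If the angle of $\bb$ is not $\vt_*$, then $|E|\ge c$ for $\vv$ near $\bb$. In that case $\theta^{2\ka-2}\le C\e$, and \eqref{eq:expansion} gives the exponent $1+1/(2\ka-2)$. If the angle is less than $\vt_*$, then $E\le-c$, and \eqref{eq:expansion} gives $\cF(\vv)-\cF(\bb)\le C\e^2$.
\end{proof}

\section{Uniqueness of blowups}\label{sec:unique}

\begin{lemma}\label{lem:2d}
If $n=2$, then every cone satisfies $(L_\si)$ for some $\si$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:planar} and Theorem~\ref{thm:loj}, two cases remain.

\medskip\noindent\emph{Case 1.} Suppose that $\bb$ has no zero on $S$. Then $\cF$ is analytic near $\bb$ in $W^{1,2}(S)\subset C(S)$, and its Hessian is a Fredholm operator from this space to its dual. For such functionals, the \L ojasiewicz--Simon inequality \cite{Sim,HJ} states that $|\cF(\vv)-\cF(\bb)|\le C\|G(\vv)\|_{W^{-1,2}}^{1+\si}$ in a $W^{1,2}$ neighborhood of the critical point, for some $\si>0$. By \eqref{eq:test} with $\VV=\bb$, this implies $(L_\si)$.

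\medskip\noindent\emph{Case 2.} Suppose that $\bb$ has zeros, all of them simple. Then $\bb\wedge\bb'=0$, so $\bb=\rho\ee$ with $\ee$ constant. Moreover, $\rho'^2+\ka^2\rho^2-2F(\rho)$ is a positive constant. After a rotation, there is therefore $\ell>0$ such that $\rho$ is odd, $\rho(\cdot+\ell)=-\rho$, and $\rho'>0$ on $[0,\ell/2)$. Equation \eqref{eq:lin} splits into the equations
\begin{equation}\label{eq:hill}
-\psi''+a|\rho|^{q-1}\psi=\ka^2\psi,
\end{equation}
with $a=q$ along $\ee$ and $a=1$ in the orthogonal directions. The potential is integrable, even and $\ell$-periodic. The function $\rho'$ is a solution for $a=q$, and $\rho$ is a solution for $a=1$. We claim that, up to multiples, there are no other $2\pi$-periodic solutions.

The monodromy over a period $\ell$ has determinant $1$ and eigenvalue $-1$. If all solutions were $2\pi$-periodic, it would equal $-\mathrm{Id}$. Then the even solution would vanish at $\ell/2$, and the odd solution would have zero derivative there. Let $\mu_{DN}(a)$ and $\mu_{ND}(a)$ be the first eigenvalues of the operator in \eqref{eq:hill} on $(0,\ell/2)$, with Dirichlet--Neumann and Neumann--Dirichlet conditions. They increase strictly with $a$, and $\mu_{DN}(1)=\ka^2=\mu_{ND}(q)$. For $a=1$, the even solution would be an eigenfunction with eigenvalue $\ka^2<\mu_{ND}(1)$, which is impossible. For $a=q$, the odd solution would be an eigenfunction with eigenvalue $\ka^2>\mu_{DN}(q)$, and so would have two zeros in $[0,\ell/2)$. Since $\rho'>0$ there, this contradicts Sturm's separation theorem. The claim follows.

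Let $\VV$ be a point nearest to $\vv$ on the orbit of $\bb$ under rotations of the domain and the target. We argue as in Step 2 of the proof of Theorem~\ref{thm:loj}, rotating so that $\VV_j=\bb$. The maps $\phi_j$ in Lemma~\ref{lem:lin} are now uniformly bounded. By \eqref{eq:f} and dominated convergence, \eqref{eq:lin} therefore holds on the whole circle. By the claim, $\phi$ is tangent to the orbit, while by construction it is normal. Hence $\|\vv-\VV\|\le C\|G(\vv)\|$, and \eqref{eq:Fdiff} gives $|\cF(\vv)-\cF(\bb)|\le C\|G(\vv)\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
By Theorem~\ref{thm:loj} and Lemma~\ref{lem:2d}, some blowup $\bb$ at $x_0$ satisfies $(L_\si)$. Fix a small $\e$, take $\eta$ from Lemma~\ref{lem:decay}, and choose $r_2\le\eta$ with $\|\uu_{x_0,r_2}-\bb\|<\eta$ and $W(x_0,r_2)<\cM(\bb)+\eta$. These inequalities persist near $x_0$. So the lemma applies, with $r_1=0$, at every nearby $x\in\Gamma^\ka(\uu)$ with $\Theta(x)=\cM(\bb)$. It gives a unique blowup $\bb_x$, close to $\bb$, with
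$$
\|\uu_{x,r}-\bb_x\|\le\omega(r).
$$
Here $\omega(r)=C|\log r|^{-\si/(1-\si)}$, or $Cr^\gamma$ under $(L^+)$, independently of $x$. The values of $\si$ in Theorem~\ref{thm:loj} give the stated rates.

Let $x_0\in\cT$. All points of $\cT$ have the same value of $\Theta$, so the estimate holds at all $x,y\in\cT$ near $x_0$. Let $\nu(x)$ be the normal of $\bb_x$ that is close to $\nu(x_0)$, and put $r=|x-y|$. We have $\|\uu_{x,s}-\uu_{y,s}\|\le Cr^\al s^{-\ka}$. Choosing $s=r^{\al/(2\ka)}$, we get
$$
|\nu(x)-\nu(y)|\le C\|\bb_x-\bb_y\|\le C\omega(r^{\al/(2\ka)})+Cr^{\al/2}.
$$
By \eqref{eq:C1} at radius $2r$, the maps $\uu_{x,r}-\bb_x$ are uniformly Lipschitz on $S$. Hence they are bounded by $C\omega(r)^{2/(n+1)}$. Since $\uu(y)=0$, it follows that
$$
H\big(\nu(x)\cdot(y-x)/r\big)\le C\omega(r)^{2/(n+1)}.
$$
Exchanging $x$ and $y$, and using the bound on $|\nu(x)-\nu(y)|$, we arrive at
$$
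|\nu(x)-\nu(y)|+r^{-1}|\nu(x)\cdot(y-x)|\le C\omega(r)^c
$$
for some $c>0$. Whitney's extension theorem provides a function $g$ with $g=0$ and $\D g=\nu$ on $\cT$ near $x_0$, whose gradient has modulus of continuity $C\omega^c$. Its zero set is the required hypersurface. The same argument applies to $\cR$.
\end{proof}

\section{Measure of the free boundary}\label{sec:measure}

We combine a compactness argument in the spirit of \cite{HHL} with an induction on the energy, as in \cite{NV}. No Reifenberg-type theorem is needed, because Lemma~\ref{lem:decay} keeps the free boundary close to one fixed direction until the energy has dropped by a definite amount. The function $d$ in Step 3 is the usual stopping distance of \cite{DS}.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The bound on $\Sigma$ is Lemma~\ref{lem:dim}. The assertions on $\cR$ and $\cT$ were proved in the last section, and the one on $\cN$ follows from the implicit function theorem. It remains to prove \eqref{eq:mink}.

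For $\ell\in\R$ put $\Gamma_\ell(r):=\{y\in\Gamma(\uu)\cap K:W(y,r)\le\ell\}$. These sets grow as $r$ decreases. Consider the following statement.
\begin{itemize}
\item[$(P_\ell)$] There are $C,r_1>0$, depending only on $\ell$ and universal quantities, such that for $x\in\Gamma(\uu)\cap K$ and $\de\le r\le r_1$, every $\de$-separated subset of $\Gamma_\ell(r)\cap B_r(x)$ has at most $C(r/\de)^{n-1}$ points.
\end{itemize}
Since $W$ is universally bounded from above, $(P_\ell)$ for large $\ell$ implies \eqref{eq:mink}.

Let $\ell_0$ be the value of $\cM$ on half-space solutions, so that its value on two-plane solutions is $2\ell_0$. We prove $(P_\ell)$ first for $\ell<\ell_0$, then for $\ell<2\ell_0$, and then for all $\ell$. At each stage we may therefore assume:
\begin{equation}\label{eq:induct}
\begin{gathered}
\text{if $\bb$ is a half-space or two-plane solution with $\cM(\bb)\le\ell$,}\\
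\text{then $(P_{\ell'})$ holds for all $\ell'<\cM(\bb)$.}
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 1.} Suppose that $(P_\ell)$ fails. For each $j$ there are then $\uu^j$ and $\de_j$ for which
$$
A_j:=\sup\,(\de_j/r)^{n-1}\#X\ge j.
$$
The supremum runs over $x\in\Gamma(\uu^j)\cap K$, radii $\de_j\le r\le1/j$, and $\de_j$-separated sets $X\subset\Gamma_\ell(r)\cap B_r(x)$. It is finite. Choose $x_j,r_j,X_j$ realizing at least $A_j/2$. Since $\#X_j\le C(r_j/\de_j)^n$, we have $\de_j/r_j\to0$.

Let $\mu_j$ be the uniform probability measure on $(X_j-x_j)/(2r_j)\subset B_{1/2}$. The definition of $A_j$ gives $\mu_j(B_s(y))\le2(4s)^{n-1}$ for $\de_j/(4r_j)\le s\le1/4$. Along a subsequence, $\mu_j$ thus converges to a probability measure $\mu$ on $\overline{B_{1/2}}$ that vanishes on $\cH^{n-1}$-null sets.

Apply Lemma~\ref{lem:compact} to $\uu^j_{x_j,2r_j}$, and let $\vv$ be the limit. In either case $\supp\mu\subset\Gamma(\vv)$. The critical zeros of a nonzero harmonic map have dimension at most $n-2$, and in case (ii) Lemma~\ref{lem:dim} applies to $\vv$. Hence there is $y\in\supp\mu$ such that either $\D\vv(y)\ne0$, or case (ii) holds and $\vv$ has a half-space or two-plane blowup $\bb$ at $y$.

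We shall find an open ball $O$ about $y$ such that $X:=X_j\cap(x_j+2r_jO)$ satisfies
\begin{equation}\label{eq:count}
\#X\le C(r_j/\de_j)^{n-1}\quad\text{for large }j,
\end{equation}
with $C$ independent of $j$. Then $\mu_j(O)\le2C/A_j\to0$, which contradicts $y\in\supp\mu$.

If $\D\vv(y)\ne0$, then by $C^1$ convergence the zeros of the rescalings near $y$ lie on uniformly Lipschitz graphs, and \eqref{eq:count} follows. We turn to the other case.

\medskip\noindent\emph{Step 2.} For $s<1/2$, the number $\cM(\vv_{y,s})$ is a limit of values $W(z_j,2sr_j)$ with $z_j\in X_j$. So $\cM(\bb)\le\ell$. Let $\e$ be a small constant fixed below, take $\eta$ from Lemma~\ref{lem:decay}, and put $\ell':=\cM(\bb)-\eta$. By \eqref{eq:induct}, $(P_{\ell'})$ holds.

Choose $s<1/4$ with $\|\vv_{y,s}-\bb\|<\eta$ and $|\cM(\vv_{y,s})-\cM(\bb)|<\eta$. Write $\uu=\uu^j$, $\de=\de_j$ and $\rho=2sr_j$. If $O$ is small and $j$ is large, then $\operatorname{diam}X<\rho/2$ and
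$$
\|\uu_{z,\rho}-\bb\|<\eta,\qquad|W(z,\rho)-\cM(\bb)|<\eta\qquad\text{for all }z\in X.
$$
Define the stopping radius
$$
\rho_z:=\min\{r\in[\de,\rho]:W(z,r)\ge\ell'\}.
$$
If $\rho_z>\de$, then $z\in\Gamma_{\ell'}(\rho_z)$. By Lemma~\ref{lem:decay}, $\|\uu_{z,r}-\bb\|\le\e$ for $\rho_z\le r\le\rho$.

Let $\nu$ be the normal of $\bb$, and let $2\rho_z\le r\le\rho/2$. By \eqref{eq:C1}, if $\e$ is small then $\uu_{z,r}$ is as close to $\bb$ as we wish in $C^1(B_{5/4}\setminus B_{3/4})$. In view of Proposition~\ref{prop:DJS}(c), we can fix $\e$ so that all free boundary points of $\uu_{z,r}$ on $S$ lie in $\{|x\cdot\nu|\le1/2\}$. It follows that
\begin{equation}\label{eq:cone}
|(z'-z)\cdot\nu|\le\tfrac12|z'-z|+\rho_z\qquad\text{for all }z,z'\in X,
\end{equation}
the case $|z'-z|<2\rho_z$ being trivial.

\medskip\noindent\emph{Step 3.} On $X$ define the $1$-Lipschitz function
$$
d(z):=\min_{z^*\in X}\big(\rho_{z^*}+|z-z^*|\big),\qquad\text{so that}\quad\de\le d(z)\le\rho_z.
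$$
Applying \eqref{eq:cone} at the minimizing point $z^*$ gives $|(z'-z)\cdot\nu|\le\frac12|z'-z|+\frac32d(z)$. If $\Pi$ is the orthogonal projection onto $\nu^\perp$, we deduce
\begin{equation}\label{eq:proj}
|z'-z|\le2|\Pi(z'-z)|+3d(z)\qquad\text{for all }z,z'\in X.
\end{equation}

Let $D_z\subset\nu^\perp$ be the disc with center $\Pi z$ and radius $d(z)/8$. Fix $\xi\in\nu^\perp$ for which $X_\xi:=\{z\in X:\xi\in D_z\}$ is nonempty, and let $z$ minimize $d$ on $X_\xi$. For $z'\in X_\xi$, \eqref{eq:proj} yields
$$
|z'-z|\le\tfrac12d(z')+3d(z)\le\tfrac12|z'-z|+\tfrac72d(z),
$$
so $|z'-z|\le7d(z)$. If $d(z)=\de$, then $\#X_\xi\le C$ by separation. If $d(z)>\de$, then $\rho_{z'}\ge d(z')\ge d(z)$ shows that $X_\xi\subset\Gamma_{\ell'}(d(z))$. We then cover $X_\xi$ by boundedly many balls of radius $d(z)$ and apply $(P_{\ell'})$. In both cases $\#X_\xi\le C(d(z)/\de)^{n-1}$, and therefore
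$$
\sum_{z'\in X}\Big(\frac\de{d(z')}\Big)^{n-1}\mathbf 1_{D_{z'}}(\xi)\le C.
$$
All the discs lie in one disc of radius $\rho$. Integrating in $\xi$ gives $\de^{n-1}\#X\le C\rho^{n-1}$, which is \eqref{eq:count}.
\end{proof}

\appendix
\section{Example of slow convergence}\label{sec:ex}

The following example is in the spirit of the one given in \cite{SUW} for $q=0$.

\begin{example}
For every $q\in(0,1)$ there is a scalar solution $u$ of \eqref{eq:system} near $0\in\R^2$, with blowup $b=H(x_2)-H(-x_2)$ at the origin, such that $\|u_{0,r}-b\|$ is not $O(r^\gamma)$ for any $\gamma>0$.
\end{example}

\begin{proof}
Let $g$ be smooth and nondecreasing, with $g=0$ on $(-\infty,0]$ and $g=2\be$ on $[1,\infty)$. Let $u$ be the bounded solution in $\R\times(-1,1)$ with $u(x_1,\pm1)=\pm g(x_1)$. By the comparison principle, $u$ is odd in $x_2$, and for $x_2>0$ it is nonnegative and nondecreasing in $x_1$. As $x_1\to-\infty$ it tends to $0$, so by nondegeneracy it vanishes near $(x_1,0)$ for very negative $x_1$. As $x_1\to+\infty$ it tends to an odd one-dimensional solution, whose slope at $0$ is positive because $2\be>H(1)$.

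The nondecreasing function $\p_2u(\cdot,0)$ thus has a largest zero, which we move to the origin. Then $0\in\Gamma(u)$ and $\D u(0)=0$. Case (i) of Lemma~\ref{lem:compact} would contradict Hopf's lemma, so $0\in\Gamma^\ka(u)$. Every blowup is odd in $x_2$, is nonnegative for $x_2>0$, and vanishes with its gradient on the negative $x_1$-axis. By Lemma~\ref{lem:planar} it equals $b$.

The set $\{u>0\}$ is connected, and in it $\zeta:=\p_1u$ is a positive solution of $\Delta\zeta=qu^{q-1}\zeta$. Fix a small $\de>0$. Near the origin, in the sector $\de\le\vp\le\pi-\de$, we have $qu^{q-1}\le Ax_2^{-2}$ with $A:=(1+\de)(\ka-1)(\ka-2)$. Let $\mu^2$ and $\psi>0$ be the first Dirichlet eigenvalue and eigenfunction of $-\p_\vp^2+A\sin^{-2}\vp$ on $(\de,\pi-\de)$. By comparison, $\zeta\ge c|x|^\mu\psi(\vp)$ in the sector near the origin. Hence $\p_1u_{0,r}\ge cr^{\mu-\ka+1}$ on a fixed ball in $B_1$, while $\p_1b=0$. This gives
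$$
\|u_{0,r}-b\|_{L^2(B_1)}\ge cr^{\mu-\ka+1}.
$$
As $\de\to0$ we have $\mu\to\ka-1$, the limiting eigenfunction being $\sin^{\ka-1}\vp$. So there is no power rate in $L^2(B_1)$, and hence none in $L^2(S)$.
\end{proof}

\end{document}
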